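\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Mct}{\mathcal M_g^{\mathrm{ct}}}
\newcommand{\Hct}{\mathcal H_g^{\mathrm{ct}}}
\DeclareMathOperator{\mdc}{mdc}
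\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}

\title{Complete $(g-1)$-dimensional families of complex Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $g\geq 2$ the closed Torelli locus in the complex moduli space $\cA_g$ contains a complete subvariety of dimension $g-1$. The best lower bound known so far was $\lfloor 2g/3\rfloor$. Together with the upper bounds of Grushevsky, Mondello, Salvati Manni and Tsimerman, this determines the largest dimension of a complete subvariety of the Torelli locus for $g\leq 15$, and of a Hodge generic one in every genus. Our subvarieties pass through every smooth hyperelliptic Jacobian. They are obtained by requiring a logarithmic $1$-form with fixed residues to have only zeros of even order.
\end{abstract}

\maketitle

\section*{Introduction}

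In \cite{Oo} Oort observed that in characteristic $p$ the abelian varieties of $p$-rank zero form a complete subvariety of $\cA_g$, the moduli space of principally polarized abelian varieties. This locus has codimension $g$, and its class is a multiple of the top Chern class $\lambda_g$ of the Hodge bundle \cite{vdG}. It cuts out complete subvarieties of codimension $g$ in the moduli space $\Mct$ of curves of compact type \cite{FvdG} and, for odd $p$, in its hyperelliptic locus $\Hct$ \cite{GP}. Over the complex numbers complete subvarieties are scarcer. Keel and Sadun \cite{KS} showed that for $g\geq 3$ neither $\cA_g$ nor $\Mct$ contains one of codimension $g$.
\medskip

From now on we work over $\bC$, with coarse moduli spaces, and $g\geq 2$. The Torelli morphism $\tau:\Mct\to\cA_g$ is proper. Its image $\cT_g$ is the \emph{closed Torelli locus}. We borrow the following notation from \cite{GMST}.

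\begin{definition*}
For a variety $V$, we write $\mdc(V)$ for the largest dimension of a complete subvariety of $V$. An irreducible subvariety of $\cA_g$ is Hodge generic if it lies in no special subvariety other than $\cA_g$.
\end{definition*}

Grushevsky, Mondello, Salvati Manni and Tsimerman computed $\mdc(\cA_g)$ and bounded $\mdc(\cT_g)$.

\begin{theorem}[{\cite[Theorems A and B, Corollary C]{GMST}}]\label{thm:GMST}
The largest dimension of a complete Hodge generic subvariety of $\cA_g$ is $g-1$, and
\[
\mdc(\cA_g)=\max\Big(g-1,\ \big\lfloor \lfloor g/2\rfloor^2/4\big\rfloor\Big).
\]
Moreover $\mdc(\cT_g)\geq\lfloor 2g/3\rfloor$ for all $g$, and $\mdc(\cT_g)\leq g-1$ for $g\leq 15$.
\end{theorem}

They suggest that $\mdc(\cT_g)\leq g-1$ in every genus, a bound that goes back to Krichever \cite{Kr}. Their results leave the value of $\mdc(\cT_g)$ open for every $g\geq 4$. In the first case, the question is whether the Schottky divisor in $\cA_4$ contains a complete threefold.

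The usual constructions do not reach $g-1$. Products of complete surfaces in $\cA_3$ and complete curves in $\cA_2$ give $\lfloor 2g/3\rfloor$. General linear sections of the Satake compactification give complete $(g-1)$-folds in $\cA_g$, but for $g\geq 3$ only surfaces in $\cT_g$, whose boundary has codimension three.
\medskip

We show that dimension $g-1$ is attained in every genus, already inside the hyperelliptic locus.

\begin{theorem}\label{thm:hyp}
Every smooth hyperelliptic curve of genus $g$ lies on an irreducible complete subvariety of $\Hct$ of dimension $g-1$. Moreover
\[
\mdc(\Hct)=\mdc(\tau(\Hct))=g-1.
\]
\end{theorem}

Since $\Hct$ has dimension $2g-1$, the theorem of Keel and Sadun has no hyperelliptic analogue. In fact a multiple of $\lambda_g$ on the hyperelliptic locus is represented by a complete subvariety of $\Hct$, as in positive characteristic (Theorem \ref{thm:class}). One of our families is completely explicit.

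\begin{theorem}\label{thm:explicit}
Let $Y_g\subset\cA_g$ be the closure of the set of Jacobians of the curves
\[
y^2=F(x),
\]
where $F\in\bC[x]$ has degree $2g+1$ and distinct roots, and its derivative $F'$ is a square. Then $Y_g$ is a complete, irreducible, rational and Hodge generic subvariety of dimension $g-1$.
\end{theorem}

The closest earlier construction is a remark in the introduction of Grushevsky and Ritzenthaler \cite{GR}. They consider the pencil with $F'=(x^g-1)^2$ and note that the roots of $F$ can only come together in triples. This gives a complete rational curve in $\cA_g$, which they state without proof to be Hodge generic. The idea of controlling collisions through a square derivative is theirs.

To obtain $g-1$ moduli, and to pass through an arbitrary hyperelliptic curve, we replace $dF/F$ by any $1$-form on $\bP^1$ with simple poles and fixed residues at the branch points. We assume that no proper partial sum of the residues is zero. This is the non-resonance condition from the study of isoresidual fibrations (see Gendron and Tahar \cite{GT}). It keeps the zeros of the form away from the nodes in every degeneration. If all the zeros have even order, counting them on one side of a node shows that the node separates an odd number of branch points from the rest. The double cover is then of compact type.
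\medskip

Theorems \ref{thm:GMST} and \ref{thm:explicit} together yield our main result.

\begin{theorem}\label{thm:main}
For every $g\geq 2$ we have $\mdc(\cT_g)\geq g-1$. Furthermore:
\begin{enumerate}[(a)]
\item $\mdc(\cT_g)=g-1$ for $2\leq g\leq 15$ and for $g=17$;
\item for the same values of $g$, the largest dimension of an irreducible complete subvariety of $\Mct$ that meets $\cM_g$ is $g-1$;
\item for every $g\geq 2$, the largest dimension of a complete Hodge generic subvariety of $\cT_g$ is $g-1$.
\end{enumerate}
\end{theorem}

Section \ref{sec:forms} contains the construction, which takes place in genus zero. In Section \ref{sec:hyp} we transfer it to hyperelliptic curves and compute its class. Theorem \ref{thm:explicit} is proved in Section \ref{sec:explicit} and Theorem \ref{thm:main} in Section \ref{sec:torelli}.

\section{Logarithmic $1$-forms on stable rational curves}\label{sec:forms}

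This section produces complete subvarieties of $\Mbar_{0,n}$ that miss a prescribed part of the boundary. We put $n=2g+2$, so that $\Mbar_{0,n}$ is a smooth projective variety of dimension $2g-1$. In this section only, we also allow $g=1$.
\medskip

Let $(C;x_1,\dots,x_n)$ be a stable curve of genus zero and set $\Sigma=x_1+\dots+x_n$. The \emph{special points} of $C$ are its marked points and its nodes. On a component with $\nu$ special points, the line bundle $\omega_C(\Sigma)$ has degree $\nu-2$. Its total degree is $2g$.

A node divides $C$ into two subcurves $C_I$ and $C_{I^c}$, indexed by the marked points they carry, and
\begin{equation}\label{eq:degree}
\deg\omega_C(\Sigma)|_{C_I}=|I|-1.
\end{equation}
We call the node \emph{odd} or \emph{even} according to the common parity of $|I|$ and $|I^c|$. Let $U\subset\Mbar_{0,n}$ be the open set of curves all of whose nodes are odd.

We begin with an upper bound. Its proof is the standard argument with affine strata (compare \cite{FvdG}).

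\begin{lemma}\label{lem:upper}
Each component of a curve in $U$ has an even number of special points, and such a curve has at most $g-1$ nodes. Every complete subvariety of $U$ has dimension at most $g-1$.
\end{lemma}

\begin{proof}
The $\nu$ special points of a component partition the $n$ marked points into $\nu$ sets of odd cardinality. As $n$ is even, so is $\nu$, and stability gives $\nu\geq4$. Thus $\omega_C(\Sigma)$ has degree at least $2$ on each component. There are therefore at most $g$ components and at most $g-1$ nodes.

Let $Y\subset U$ be irreducible and complete, and suppose that its general member has $j$ nodes. We show that $\dim Y\leq g-1-j$ by descending induction on $j$. The general point of $Y$ lies in an open stratum $S\simeq\prod_v\cM_{0,\nu_v}$, which is affine. Hence $Y\cap S$ is a dense affine open subset of $Y$. If $\dim Y>0$, its complement is non-empty and of pure codimension one, and it parametrizes curves with more than $j$ nodes. This is impossible when $j=g-1$. For smaller $j$ it gives $\dim Y-1\leq g-2-j$.
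\end{proof}

\begin{definition}
A vector $m=(m_1,\dots,m_n)\in\bC^n$ is non-resonant if $\sum_{i=1}^n m_i=0$ and $\sum_{i\in I}m_i\neq0$ for every non-empty proper subset $I$ of $\{1,\dots,n\}$.
\end{definition}

Let $\pi:\cC\to\Mbar_{0,n}$ be the universal curve and $\cC^o\subset\cC$ the locus where $\pi$ is smooth. We again write $\Sigma$ for the sum of the $n$ sections. Since $\pi_*\omega_\pi=0$, taking residues gives an exact sequence
\[
0\to\pi_*\omega_\pi(\Sigma)\to\cO^{\oplus n}\to R^1\pi_*\omega_\pi=\cO,
\]
in which the last arrow is the sum. So each vector $m$ with sum zero determines a unique section $\omega_m$ of $\omega_\pi(\Sigma)$ with residue $m_i$ along the $i$-th section. We denote its zero scheme by $D_m\subset\cC$.

\begin{lemma}\label{lem:zeros}
If $m$ is non-resonant, then $D_m$ is contained in $\cC^o\setminus\Sigma$. It is a relative effective Cartier divisor, finite and flat of degree $2g$ over $\Mbar_{0,n}$.
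\end{lemma}

\begin{proof}
A section of $\omega_C(\Sigma)$ vanishes at a special point exactly when its residue there is zero. At $x_i$ the residue is $m_i\neq0$. At the node between $C_I$ and $C_{I^c}$, the residue on the branch in $C_I$ is $-\sum_{i\in I}m_i\neq0$, by the residue theorem on $C_I$. Hence $D_m$ contains no special point of any fibre.

Every component of a fibre has a special point, so $D_m$ contains no such component. It is therefore a relative Cartier divisor. It is proper and quasi-finite over the base, of degree $\deg\omega_C(\Sigma)=2g$.
\end{proof}

We now require $D_m$ to be divisible by two. Let $S_d$ be the $d$-th symmetric power of $\cC^o$ relative to $\Mbar_{0,n}$. It is smooth of relative dimension $d$, and it represents the relative effective divisors in $\cC^o$ that are finite and flat of degree $d$. Consider the doubling map
\[
\delta:S_g\to S_{2g},\qquad E\mapsto 2E.
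\]
This map is finite and injective. It is also unramified: in local coordinates it is a product of maps $G\mapsto G^2$ on monic polynomials, whose differentials $\dot G\mapsto 2G\dot G$ are injective. Thus $\delta$ is a closed immersion of smooth varieties, of codimension $g$.

For non-resonant $m$, Lemma \ref{lem:zeros} shows that $D_m$ defines a section $s_m:\Mbar_{0,n}\to S_{2g}$. We define the closed subscheme
\[
X_m=s_m^{-1}\big(\delta(S_g)\big)\subset\Mbar_{0,n}.
\]
Its points are the curves on which all zeros of $\omega_m$ have even order.

\begin{proposition}\label{prop:X}
Let $m$ be non-resonant. Then:
\begin{enumerate}[(a)]
\item $X_m$ is projective and is contained in $U$;
\item $X_m$ is locally defined by $g$ equations, and all its components have dimension $g-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The scheme $X_m$ is closed in $\Mbar_{0,n}$, hence projective. Take a curve $C$ in $X_m$ and a node dividing it into $C_I$ and $C_{I^c}$. On $C$ the divisor of $\omega_m$ is $2E$, with $E$ supported at smooth points. By \eqref{eq:degree},
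\[
|I|-1=2\deg(E|_{C_I}).
\]
So the node is odd, which proves (a).

The subvariety $\delta(S_g)$ is locally defined by $g$ equations in $S_{2g}$, so the same is true of $X_m$ in $\Mbar_{0,n}$. Each component thus has dimension at least $(2g-1)-g=g-1$. The opposite inequality follows from (a) and Lemma \ref{lem:upper}.
\end{proof}

As $m$ varies, these subvarieties cover $\cM_{0,n}$.

\begin{lemma}\label{lem:cover}
Every point of $\cM_{0,n}$ lies on $X_m$ for some non-resonant $m$.
\end{lemma}

\begin{proof}
Choose a coordinate in which all the $x_i$ are finite, and put $f=\prod_i(x-x_i)$. For a non-zero polynomial $G$ of degree at most $g$, consider
\[
\omega=\frac{G(x)^2\,dx}{f(x)}.
\]
This form has order $2(g-\deg G)$ at infinity. It is therefore a section of $\omega_{\bP^1}(\Sigma)$ whose zeros all have even order. Its residues $m_i(G)=G(x_i)^2/f'(x_i)$ sum to zero. It remains to choose $G$ so that $m(G)$ is non-resonant.

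For a non-empty proper subset $I$, the sum $q_I(G)=\sum_{i\in I}m_i(G)$ is a quadratic form in $G$. We claim that it is not identically zero. Since $q_{I^c}=-q_I$, we may assume $|I|\leq g+1$. Pick $i_0\in I$ and take $G=\prod_{i\in I\setminus\{i_0\}}(x-x_i)$. Then $q_I(G)=m_{i_0}(G)\neq0$, as claimed. A general $G$ lies on none of the finitely many quadrics $q_I=0$.
\end{proof}

\section{Application to the hyperelliptic locus}\label{sec:hyp}

Here we pass from pointed rational curves to their double covers.

\subsection{Complete families of hyperelliptic curves of compact type}

Let $\overline{\cH}_g$ be the closure in $\Mbar_g$ of the locus $\cH_g$ of smooth hyperelliptic curves, so that $\Hct=\overline{\cH}_g\cap\Mct$. We use the following standard facts (see \cite{HM} and \cite{AL}). There is a finite surjective morphism
\[
\varphi:\Mbar_{0,2g+2}\to\overline{\cH}_g
\]
that extends the quotient map $\cM_{0,2g+2}\to\cH_g$. It sends a pointed curve $C$ to the stable model of its admissible double cover $\widetilde C$. This cover is branched at the marked points and at the odd nodes, and it has two nodes over each even node.

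\begin{lemma}\label{lem:ct}
We have $\varphi^{-1}(\Hct)=U$.
\end{lemma}

\begin{proof}
If all nodes of $C$ are odd, each component and each node of $C$ has a single preimage. Then $\widetilde C$ has the same dual graph as $C$, which is a tree.

Suppose instead that $C$ has an even node. The preimages of its two sides are connected, because each side contains a branch point, and they meet at two nodes. So the dual graph of $\widetilde C$ contains a cycle. Passing to the stable model does not change the first Betti number of the dual graph.
\end{proof}

The next statement contains the existence part of Theorem \ref{thm:hyp}.

\begin{theorem}\label{thm:sub}
Let $Z\subset\Hct$ be an irreducible closed subvariety and let $[C]\in Z$ be a smooth curve. Then $Z$ contains an irreducible complete subvariety through $[C]$ of dimension at least $\dim Z-g$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:ct}, $\varphi^{-1}(Z)$ is a closed subset of $U$. Choose a component $Z'$ of it that maps onto $Z$, and a point $z\in Z'$ over $[C]$. Then $z\in\cM_{0,n}$, so $z\in X_m$ for some non-resonant $m$ by Lemma \ref{lem:cover}.

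Let $X$ be a component of $Z'\cap X_m$ through $z$. As $X_m\subset U$, the set $X$ is closed in $X_m$ and hence complete. As $X_m$ is locally defined by $g$ equations, $\dim X\geq\dim Z'-g$. Since $\varphi$ is finite, $\varphi(X)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
The maps $U\to\Hct\to\tau(\Hct)$ are proper and surjective. So the preimage in $U$ of a complete subvariety of either target is complete. Lemma \ref{lem:upper} then bounds both values of $\mdc$ by $g-1$.

Theorem \ref{thm:sub} with $Z=\Hct$ gives an irreducible complete subvariety of dimension $g-1$ through any smooth hyperelliptic curve. Its image in $\cA_g$ has the same dimension, because $\tau$ is injective on $\cM_g$.
\end{proof}

\subsection{The cohomology class of the families}

The following formula is not needed for the other results. It shows that $X_m$ is never empty, and that it plays the role of the $p$-rank zero locus.

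\begin{theorem}\label{thm:class}
For every non-resonant $m$ we have $[X_m]=4^g\,\varphi^*\lambda_g$ in $H^{2g}(\Mbar_{0,2g+2},\bQ)$.
\end{theorem}

\begin{proof}
We first show that for $n=4$ the scheme $X_m$ consists of two reduced points. In this case $U=\cM_{0,4}$. Put the marked points at $0,1,t,\infty$. Then $\omega_m=P(x)\,dx/\big(x(x-1)(x-t)\big)$, where
\[
P(x)=-m_4x^2-\big((m_1+m_2)t+m_1+m_3\big)x+m_1t.
\]
The scheme $X_m$ is defined by the discriminant of $P$,
\[
d(t)=\big((m_1+m_2)t+m_1+m_3\big)^2+4m_1m_4t.
\]
This is a polynomial of degree two in $t$, with discriminant $16\,m_1m_2m_3m_4\neq0$. Also $d(0)=(m_1+m_3)^2$ and $d(1)=(m_1+m_4)^2$ are non-zero. So $d$ has two simple roots in $\cM_{0,4}$.
\smallskip

In general, the homology of $\Mbar_{0,n}$ is spanned by the classes of the closed strata \cite{Ke}. It suffices to evaluate both sides on a closed stratum $S$ of dimension $g$. The general curve in $S$ has $g-1$ nodes and $g$ components.

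Suppose that one of these nodes is even. Then $S\cap X_m=\emptyset$ by Proposition \ref{prop:X}. Moreover $\varphi(S)$ lies in the divisor $\Delta_0$ of curves with a non-separating node. There $\lambda_g$ vanishes, because after a finite base change the residue at that node is a trivial quotient of the Hodge bundle. Both sides give zero.

Otherwise, Lemma \ref{lem:upper} and $\sum_v(\nu_v-2)=2g$ force every component to have four special points. Thus $S\simeq(\Mbar_{0,4})^g$. On the $v$-th component, $\omega_m$ restricts to $\omega_{m^v}$, where the four entries of $m^v$ are the sums of the $m_i$ over the four branches at $v$. Each $m^v$ is non-resonant.

Over $S$, the divisor $D_m$ is the disjoint union of the pull-backs of the $D_{m^v}$. Hence $X_m\cap S=\prod_vX_{m^v}$ as schemes, and this is a set of $2^g$ reduced points. As $X_m$ is a local complete intersection, $[X_m]\cdot[S]=2^g$.

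On the other hand, after a finite base change the Hodge bundle on $S$ is the direct sum of the Hodge line bundles of $g$ curves of genus one, one for each factor. The $j$-invariant has degree $6$ on $\Mbar_{0,4}$, and $12\lambda_1$ is the class of a point of the $j$-line. So each of these line bundles has degree $1/2$ on its factor. We get $\varphi^*\lambda_g\cdot[S]=2^{-g}$, and the formula follows.
\end{proof}

\section{Polynomials whose derivative is a square}\label{sec:explicit}

We now examine the family attached to the residues $(1,\dots,1,-N)$, where $N=2g+1$. For $(a_2,\dots,a_g,t)\in\bC^g$ put
\begin{equation}\label{eq:F}
G(x)=x^g+a_2x^{g-2}+\dots+a_g,\qquad F(x)=t+\int_0^xG(u)^2\,du.
\end{equation}
Up to a translation of $x$ and a constant factor, every polynomial of degree $N$ with square derivative has this form.

Let $B\subset\bC^g$ be the open set where $F$ has distinct roots. It is non-empty, since for fixed $G$ only finitely many $t$ are excluded. The group $\bC^*$ acts by $F(x)\mapsto s^NF(x/s)$, with weights $2,\dots,g,N$. The quotient $B/\bC^*$ is open in the weighted projective space $\bP(2,\dots,g,N)$, so it is rational of dimension $g-1$. The Jacobians of the curves $y^2=F(x)$ define a morphism
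\[
\psi:B/\bC^*\to\cA_g,
\]
and $Y_g$ is the closure of its image.

\begin{proposition}\label{prop:rational}
The variety $Y_g$ is complete, and $\psi$ is birational onto it.
\end{proposition}

\begin{proof}
The vector $m=(1,\dots,1,-N)$ is non-resonant. Mark on $\bP^1$ the roots of $F$, followed by $\infty$. Then $\omega_m=dF/F=G^2dx/F$, so this pointed curve lies in $X_m$. Hence $Y_g$ is a closed subset of $\tau(\varphi(X_m))$, which is complete by Proposition \ref{prop:X} and Lemma \ref{lem:ct}.
\smallskip

Suppose that $F$ and $\widetilde F$ have the same image under $\psi$. By the Torelli theorem, some automorphism $\gamma$ of $\bP^1$ maps the branch points of the first curve to those of the second. If $\gamma(\infty)=\infty$, then $\gamma(x)=sx$, because the roots of both polynomials sum to zero. In that case $F$ and $\widetilde F$ lie in the same $\bC^*$-orbit. We show that for general $F$ there is no other case.

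If $\gamma(\infty)\neq\infty$, then $u=\gamma^{-1}(\infty)$ is a root of $F$. Comparing residues gives
\[
\gamma^*\Big(\frac{d\widetilde F}{\widetilde F}\Big)=\frac{dF}{F}-(N+1)\frac{dx}{x-u}=\frac{Q\,dx}{F},
\qquad Q=F'-(N+1)\frac{F}{x-u}.
\]
The polynomial $Q$ has degree $2g$ and leading coefficient $-1/N$. The left-hand side has only zeros of even order, so $Q$ is a square.

The pairs $(F,u)$ with $F$ as in \eqref{eq:F} and $F(u)=0$ form an affine space with coordinates $a_2,\dots,a_g,u$, which is finite over $\bC^g$. The pairs for which $Q$ is a square form a closed subset. It is enough to find one pair outside it.

Take $F=(x^N-1)/N$ and $u=1$, and put $R=N(x-1)Q$. Then
\[
R=-x^N-Nx^{N-1}+N+1,\qquad R'=-Nx^{N-2}(x+N-1).
\]
As $R(0)\neq0$, the greatest common divisor of $R$ and $R'$ has degree at most one. A square root of $Q$ would be a common divisor of degree $g\geq2$. So $Q$ is not a square. Thus $\psi$ is generically injective, hence birational onto $Y_g$.
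\end{proof}

To compute the Hodge group we need a theorem of Zarhin and a lemma on Lie algebras.

\begin{theorem}[\cite{Za}]\label{thm:Zarhin}
Let $K$ be a field of characteristic zero. Let $F\in K[x]$ be irreducible of degree $N\geq5$, with Galois group the symmetric or the alternating group on $N$ letters. Then the Jacobian of $y^2=F(x)$ has endomorphism ring $\bZ$ over $\overline K$.
\end{theorem}

The lemma is a special case of the recognition results in \cite[Chapter 1]{Ka}. We include a direct proof.

\begin{lemma}\label{lem:Lie}
Let $V$ be a complex symplectic space of dimension at least $4$, and let $\fg\subset\fsp(V)$ be a Lie subalgebra acting irreducibly on $V$. Put $\zeta=e^{\pi i/3}$. If $\fg$ is normalized by a diagonalizable $T\in\Sp(V)$ with eigenvalues $\zeta,\zeta^{-1},1,\dots,1$, then $\fg=\fsp(V)$.
\end{lemma}

\begin{proof}
Write $V=\bC e_+\oplus W\oplus\bC e_-$, where $Te_\pm=\zeta^{\pm1}e_\pm$, $\langle e_+,e_-\rangle=1$ and $W=\ker(T-1)$. Give the three summands the degrees $1,0,-1$. Identify $\fsp(V)$ with $\Sym^2V$ by $(uv)(w)=\langle u,w\rangle v+\langle v,w\rangle u$.

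Conjugation by $T$ acts as $\zeta^j$ on the part of degree $j$, for $-2\leq j\leq2$. These five numbers are distinct, so $\fg=\bigoplus_j\fg_j$ is a graded subalgebra.

The line $\bC e_+$ is killed by $\fg_1\oplus\fg_2$ and is preserved by $\fg_0$. By irreducibility and the Poincar\'e--Birkhoff--Witt theorem, $e_+$ generates $V$ under $\fg_{-1}\oplus\fg_{-2}$. In degree zero this says that $\fg_{-1}e_+=W$. Since $\fg_{-1}\subset e_-W$ and $(e_-w)(e_+)=-w$, we get $\fg_{-1}=e_-W$. In the same way $\fg_1=e_+W$. For $w,w'\in W$ we have
\begin{gather*}
[e_\pm w,e_\pm w']=\langle w,w'\rangle e_\pm^2,\qquad [e_+^2,e_-^2]=4e_+e_-,\\
[e_+w,e_-w']=ww'+\langle w,w'\rangle e_+e_-.
\end{gather*}
As $W$ is a non-zero symplectic space, these brackets show that $\fg$ contains $e_\pm^2$, $e_+e_-$ and $\Sym^2W$.
\end{proof}

We apply these results to the pencil considered in \cite{GR}.

\begin{proposition}\label{prop:generic}
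Let $G=x^g-1$. For very general $t$, the Jacobian of $y^2=F(x)$ has Hodge group $\Sp_{2g}$.
\end{proposition}

\begin{proof}
Here $F=F_0+t$, with
\[
F_0=\frac{x^{2g+1}}{2g+1}-\frac{2x^{g+1}}{g+1}+x.
\]
The critical points of $F_0$ are the $g$-th roots of unity $\xi$, and each has ramification index three. The critical values are $F_0(\xi)=c\,\xi$, where $c=2g^2/\big((2g+1)(g+1)\big)$, so they are distinct. The monodromy group of $F_0:\bC\to\bC$ is therefore transitive and generated by $3$-cycles. Such a group is the alternating group \cite[Lemma 4.4.4]{Se}.

Outside a countable set of values of $t$, the Hodge groups of the fibres correspond to one another under parallel transport \cite[Lemma 4]{An}. In particular they are normalized by the monodromy. Choose a transcendental $t$ outside this set. Let $J$ be the corresponding Jacobian, let $V=H_1(J,\bC)$, and let $\fg$ be the complexified Lie algebra of its Hodge group.

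The Galois group of $F_0+t$ over $\overline\bQ(t)$ is the monodromy group of $F_0$. Theorem \ref{thm:Zarhin} then gives $\End(J)=\bZ$. The Hodge group is connected and reductive, with commutant $\End(J)\otimes\bQ$, so $\fg$ acts irreducibly on $V$.

At $t=-c$ the curve has a single singular point, an ordinary cusp, near which the family is $y^2=z^3+(t+c)$. The Milnor fibre is a torus with one boundary component, and its homology is a symplectic plane in $V$. The local monodromy has eigenvalues $e^{\pm\pi i/3}$ on this plane and is the identity on its orthogonal complement. Lemma \ref{lem:Lie} gives $\fg=\fsp(V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
By Proposition \ref{prop:rational}, $Y_g$ is complete, irreducible and rational of dimension $g-1$. By Proposition \ref{prop:generic}, it contains a point with Hodge group $\Sp_{2g}$. Such a point lies in no proper special subvariety of $\cA_g$.
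\end{proof}

\section{Complete subvarieties of the Torelli locus}\label{sec:torelli}

It remains to compare our families with the known upper bounds.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The variety $Y_g$ lies in $\cT_g$ and is complete and Hodge generic of dimension $g-1$. This gives $\mdc(\cT_g)\geq g-1$. Together with the first assertion of Theorem \ref{thm:GMST}, it also gives (c).

For $2\leq g\leq15$ and for $g=17$, the formula in Theorem \ref{thm:GMST} reads $\mdc(\cA_g)=g-1$. This proves (a).

Finally, $\tau$ is injective on $\cM_g$, so it preserves the dimension of any irreducible subvariety of $\Mct$ that meets $\cM_g$. Hence (b) follows from (a) and Theorem \ref{thm:hyp}.
\end{proof}

\begin{remark}
We close by noting the limits of these results.
\begin{enumerate}[a)]
\item For $g=16$ and $g\geq18$ we do not prove the inequality $\mdc(\cT_g)\leq g-1$ suggested in \cite{GMST}. Theorem \ref{thm:main} shows that it cannot be improved in any genus.
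\item Since $\cH_g$ is affine, all our families contain reducible curves. They give no new information on complete subvarieties of $\cM_g$, nor on complete subvarieties of $\Mct$ through a general curve of genus $g\geq3$.
\end{enumerate}
\end{remark}

\end{document}
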